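\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calR}{\mathcal R}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}

\title[Cost and Rank One Isometries]{Cost, Volume Growth and Rank One Isometries of CAT(0) Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in a locally compact group acting properly and cocompactly on an unbounded proper CAT(0) space. We prove that $\Gamma$ contains a rank one isometry or has fixed price one. In particular, every CAT(0) group with positive first $\ell^2$-Betti number is acylindrically hyperbolic, which answers a question of Osin for this class of groups. For CAT(0) groups without rank one isometries, we also show that the rank gradient and the growth of torsion in first homology vanish along every Farber sequence. These statements were known for the model spaces of the Rank Rigidity Conjecture, or for some of them, and we obtain them without any classification. The proof combines sparse random covers with a new growth criterion: if there is no rank one isometry, then volume growth is not purely exponential.
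\end{abstract}
\maketitle

\section{Introduction}

Throughout, $X$ is an unbounded proper CAT(0) space, and $G$ is a locally compact second countable group acting on $X$ continuously, properly and cocompactly by isometries. We do not assume that geodesics in $X$ extend. Lattices $\Gamma<G$ are the \emph{CAT(0) lattices} of Caprace and Monod \cite{CM}. The choice $G=\Gamma$ gives all infinite CAT(0) groups. Other examples are $\mathrm{SL}_3(\bbZ)$, non-uniform tree lattices, and Kac--Moody groups over large finite fields.

An isometry of $X$ has \emph{rank one} if it translates along a geodesic line which does not bound a flat half-plane. One such element makes a group behave in many ways like a hyperbolic group. Much less is known when there is none. For a geodesically complete space with a cocompact lattice, the Rank Rigidity Conjecture \cite{BallmannBuyalo,CS} predicts that $X$ is then a higher-rank symmetric space, a higher-rank Euclidean building, or a product.

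Lattices in each of these three models have recently been shown to have \emph{fixed price one}: all of their essentially free probability measure preserving (p.m.p.)\ actions have cost one. The proofs use the structure of the model at hand. We show that the absence of rank one isometries is already enough.

\begin{theorem}\label{thm:main}
If a lattice $\Gamma<G$ contains no rank one isometry, then $\Gamma$ has fixed price one.
\end{theorem}

Read in the other direction, the theorem produces a rank one isometry from a measure-theoretic invariant of the abstract group.

\begin{corollary}\label{cor:osin}
Let $\Gamma<G$ be a lattice. Suppose that $b_1^{(2)}(\Gamma)>0$, or only that some essentially free p.m.p.\ action of $\Gamma$ has cost greater than one. Then $\Gamma$ contains a rank one isometry and is acylindrically hyperbolic.
\end{corollary}

Osin asked whether every finitely presented group with $b_1^{(2)}>0$ is acylindrically hyperbolic. He proved this for groups which virtually surject onto $\bbZ$, and hence for residually finite groups \cite{OsinBetti}. CAT(0) groups need have neither property \cite{BurgerMozes}. Corollary~\ref{cor:osin} settles the question for all of them, and also for non-uniform CAT(0) lattices, which need not be finitely generated. For general finitely generated groups the statement is false, since there are torsion groups with $b_1^{(2)}>0$ \cite{LuckOsin}.

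There is a counterpart of Theorem~\ref{thm:main} for integral homology. Write $d(\Gamma)$ for the least number of generators of $\Gamma$, fix a point $o\in X$, and put
\[
 (\Gamma\backslash G)_{\le T}
 =\{\Gamma g: d(\gamma go,go)\le T\text{ for some }\gamma\in\Gamma\setminus\{1\}\}.
\]
A sequence of lattices $\Gamma_n$ is \emph{BS-convergent} if $\vol((\Gamma_n\backslash G)_{\le T})/\vol(\Gamma_n\backslash G)\to0$ for every $T$. It is \emph{uniformly discrete} if some identity neighbourhood of $G$ meets every conjugate of every $\Gamma_n$ trivially.

\begin{theorem}\label{thm:homology}
Suppose that $G$ contains no rank one isometry. For every uniformly discrete BS-convergent sequence of cocompact lattices $\Gamma_n<G$,
\[
 \frac{d(\Gamma_n)+\log|H_1(\Gamma_n;\bbZ)_{\tors}|}{\vol(\Gamma_n\backslash G)}\longrightarrow0.
\]
\end{theorem}

The lattices may have torsion. When $G$ is discrete, uniform discreteness is automatic and the BS-convergent sequences are the Farber sequences of finite-index subgroups. So a CAT(0) group has a rank one isometry as soon as its rank gradient, one of its mod $p$ homology gradients in degree one, or its torsion growth in degree one is positive along one Farber sequence. The torsion statement appears to be new even for irreducible lattices in a product of two general CAT(0) spaces.

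Flats of a given dimension yield a rate of decay.

\begin{theorem}\label{thm:rate}
Suppose that any two points of $X$ lie in an $r$-dimensional flat, where $r\ge2$. There are constants $C,R_0$ with the following property. If $R\ge R_0$ and every nontrivial element of a cocompact lattice $\Gamma<G$ moves every point of $X$ by at least $2R$, then
\[
 d(\Gamma)+\log|H_1(\Gamma;\bbZ)_{\tors}|\le C\vol(\Gamma\backslash G)\,R^{(1-r)/2}(\log R)^2.
\]
\end{theorem}

Theorems~\ref{thm:main} and \ref{thm:homology} rest on a statement about volume growth. Let $v(t)$ be the left Haar measure of $\{g\in G:d(o,go)\le t\}$, and let $h=\lim_{t\to\infty}t^{-1}\log v(t)$.

\begin{theorem}\label{thm:growth}
If $G$ contains no rank one isometry, then $v(t)e^{-ht}\to\infty$ as $t\to\infty$.
\end{theorem}

In the opposite case, suppose that $G$ is discrete, is not virtually cyclic, and contains a rank one isometry. This isometry is contracting \cite{BF}, so $v(t)e^{-ht}$ is bounded by a theorem of Yang \cite{Yang}. Thus \emph{a CAT(0) group which is not virtually cyclic has a rank one isometry if and only if its orbit growth is purely exponential}. For closed nonpositively curved manifolds this follows from Knieper's asymptotics \cite{Knieper}, whose higher-rank case uses the classification.

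We turn to earlier work. Rank rigidity is known for Riemannian manifolds \cite{Ballmann85,BurnsSpatzier}, for two-dimensional complexes \cite{BallmannBrin}, for buildings \cite{CF} and for cube complexes \cite{CS}. Stadler has proved it under further hypotheses on flats \cite{Stadler}. To our knowledge it is open in general.

Fixed price one for lattices in higher-rank semisimple Lie groups, and in products of trees, is due to Fr\k{a}czyk, Mellick and Wilkens \cite{FMW}. Mellick treated further products of algebraic groups \cite{Mellick}, and Khezeli treated all products of two infinite countable groups \cite{Khezeli}. General criteria were found by Bevilacqua and Bowen \cite{BB} and by Slutsky \cite{SlutskyProduct}, whose product-neighbourhood criterion covers affine buildings. A group without fixed price has since been constructed \cite{OpenAI}. That example also shows that, for general groups, the second hypothesis of Corollary~\ref{cor:osin} is strictly weaker than the first.

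For torsion in first homology, Ab\'ert, Gelander and Nikolov proved vanishing for right-angled groups \cite{AGN}. The work closest to ours is that of Slutsky \cite{SlutskyCovers}. He introduced scaffolded Poisson covers and used them to prove the conclusions of Theorems~\ref{thm:homology} and \ref{thm:rate} for torsion-free lattices in symmetric spaces and affine buildings. His geometric input is the explicit formula $v(t)\asymp t^{(r-1)/2}e^{ht}$.

We do not prove the Rank Rigidity Conjecture, and we do not answer Osin's question beyond CAT(0) lattices. The converse of Theorem~\ref{thm:main} is false: the right-angled Artin group of a path with four vertices has rank one isometries and has fixed price one.

\medskip
\paragraph{\textbf{Overview of the Proof}}
The covering construction is taken from \cite{SlutskyCovers}. One samples points at density about $1/v(t)$, surrounds them by balls of radius $t$, and falls back on a fixed fine net wherever these balls leave a gap. Up to the contribution of the gaps, the number of neighbouring pairs per unit volume is of order $v(2t)/v(t)^2$. If this ratio can be made small, one gets few generators and little torsion. That small product sets also give fixed price one is the principle of \cite{SlutskyProduct}. We include proofs of both steps in the form we need, but the ideas behind them belong to those papers.

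Our contribution is to make the ratio small with no formula for $v$ and no structure theory for $X$. We look at the points which lie almost on a given geodesic segment, at a given distance from its origin. If this set has small diameter at many places along one segment, two of these places nearly agree modulo $G$, and closing up gives a rank one isometry. Otherwise almost every long element of $G$ has many almost geodesic factorizations. A count of these factorizations shows that $v(t)e^{-ht}$ is unbounded. Finally, if $v(2t)/v(t)^2$ stayed away from zero, repeated doubling would force $v(t)e^{-ht}$ to be bounded.

\medskip
\paragraph{\textbf{Organization of the paper.}}
Section~\ref{sec:prelim} gathers the facts we use about volume, rank one isometries, nets and cost. Section~\ref{sec:growth} contains the geometric argument and proves Theorem~\ref{thm:growth}. Section~\ref{sec:covers} builds the random covers and proves Theorems~\ref{thm:homology} and \ref{thm:rate}. Section~\ref{sec:price} carries the construction over to p.m.p.\ actions and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:osin}.

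\section{Preliminaries}\label{sec:prelim}

Balls are closed unless stated otherwise, and geodesics have unit speed. Let $\mu$ be a left Haar measure on $G$, and write
\[
 |g|=d(o,go),\qquad B_t=\{g\in G:|g|\le t\},\qquad v(t)=\mu(B_t).
\]
For $t>0$ the set $B_t$ is a compact identity neighbourhood. Since $X$ is unbounded, $G$ is not compact and $v(t)\to\infty$. Fix $c\ge0$ such that every point of $X$ is within $c$ of the orbit $Go$.

\subsection{Volume growth}

\begin{lemma}\label{lem:volume}
\leavevmode
\begin{enumerate}[label=(\roman*),leftmargin=2.4em]
\item For every $p\in X$, the set $\{k\in G:d(ko,p)\le c+1\}$ has measure at least $v(1)$.
\item For every $a\ge0$ there is $C_a$ such that $v(t+a)\le C_av(t)$ for all $t\ge c+1$.
\item The limit $h=\lim t^{-1}\log v(t)$ exists and is finite, and there is $C$ such that $v(t)\ge C^{-1}e^{ht}$ for all $t\ge c+1$.
\end{enumerate}
\end{lemma}

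\begin{proof}
The set in (i) contains $gB_1$ for any $g$ with $d(go,p)\le c$.

For (ii), cover the compact ball $B(o,a+c+1)$ by finitely many open balls of radius $c+1$ with centres $g_io$. If $|g|\le t+a$, some $p\in[o,go]$ satisfies $d(o,p)\le a+c+1$ and $d(p,go)\le t-c-1$. Then $g\in g_iB_t$ for some $i$.

For (iii), let $|g|\le s+t$, and choose $p\in[o,go]$ with $d(o,p)\le s$ and $d(p,go)\le t$. By (i), the elements $k$ with $|k|\le s+c+1$ and $|k^{-1}g|\le t+c+1$ form a set of measure at least $v(1)$. Integration over $g$ gives
\[
 v(1)\,v(s+t)\le v(s+c+1)\,v(t+c+1).
\]
By (ii), there is $C$ with $v(s+t)\le Cv(s)v(t)$ for $s,t\ge c+1$. Fekete's lemma, applied to $\log(Cv)$, gives the claim.
\end{proof}

\subsection{Rank one isometries}

Convergence to the visual boundary is understood in the cone topology. We use the following closing lemma \cite[Lemmas III.3.1 and III.3.2]{Ballmann}.

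\begin{lemma}[Ballmann]\label{lem:closing}
Let $\ell$ be a geodesic line in a proper CAT(0) space which does not bound a flat half-plane. Let $\gamma_m$ be isometries with $\gamma_mo\to\ell(+\infty)$ and $\gamma_m^{-1}o\to\ell(-\infty)$. Then $\gamma_m$ has rank one for all large $m$.
\end{lemma}

Selberg's recurrence argument transfers rank one isometries to lattices.

\begin{lemma}\label{lem:lattice}
If $G$ contains a rank one isometry, then so does every lattice $\Gamma<G$.
\end{lemma}

\begin{proof}
Let $g\in G$ translate along a line $\ell$ which bounds no flat half-plane, towards $\ell(+\infty)$. Let $U_m$ be a decreasing basis of identity neighbourhoods. Right translation by $g$ preserves the finite measure on $\Gamma\backslash G$. By Poincar\'e recurrence there are $n_m\ge m$ and $u_m,u_m'\in U_m$ such that $\gamma_m=u_mg^{n_m}(u_m')^{-1}$ lies in $\Gamma$. Since $u_m,u_m'\to1$, we have $\gamma_m^{\pm1}o\to\ell(\pm\infty)$. Now apply Lemma~\ref{lem:closing}.
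\end{proof}

\subsection{Scaffolds}

Let $W,W'$ be compact identity neighbourhoods in $G$. A \emph{$(W,W')$-scaffold} is a set $Z\subset G$ such that the translates $zW$, $z\in Z$, are pairwise disjoint and $ZW'=G$. We give $Z$ the pseudometric $d(x,x')=d(xo,x'o)$ and write $Z(x,t)=\{z\in Z:d(x,z)\le t\}$.

Let $\mathsf E(Z)$ be the $\Delta$-complex whose $k$-cells are all ordered $(k+1)$-tuples in $Z$, with repetitions allowed. It is contractible. Let $P_D(Z)$ be the subcomplex of cells of dimension at most two and diameter at most $D$.

\begin{lemma}\label{lem:scaffold}
There are constants $A,D\ge1$, depending on $W$ and $W'$, such that every $(W,W')$-scaffold $Z$ has the following properties. The complex $P_D(Z)$ is connected and simply connected, and
\begin{equation}\label{eq:balls}
 A^{-1}v(t)\le|Z(x,t)|\le Av(t)\qquad(x\in Z,\ t\ge D).
\end{equation}
\end{lemma}

\begin{proof}
Choose $a$ with $W\cup W'\subset B_a$, and put $\rho=c+a$ and $D=2\rho+2$. The sets $zW$ with $z\in Z(x,t)$ are disjoint and lie in $xB_{t+a}$. The sets $zW'$ with $z\in Z(x,t)$ cover $xB_{t-a}$. Together with Lemma~\ref{lem:volume}(ii), this gives \eqref{eq:balls}.

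Choose a map $\pi:X\to Z$ with $d(p,\pi(p)o)\le\rho$. Points at distance at most one have images at distance at most $2\rho+1<D$, so $P_D(Z)$ is connected.

Given an edge $(x,x')$, subdivide $[xo,x'o]$ into pieces of length at most one, using the midpoint as a division point. The images under $\pi$ of the division points in the first half are within $D/2+\rho<D$ of $x$. Those from the second half are equally close to $x'$. Hence the edge is homotopic to the path from $x$ to $x'$ through these images.

An edge loop determines a piecewise geodesic loop in $X$, which bounds a continuous disc. Triangulate the disc so that all corners and midpoints are vertices and each triangle has image of diameter at most one. Applying $\pi$ to the vertices contracts the edge loop.
\end{proof}

\subsection{Cost, cross sections, and Gabber's estimate}

Let $\calR$ be a p.m.p.\ countable Borel equivalence relation on $(Z,\nu)$. The mass of a Borel set $\mathcal E\subset\calR$ is
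\[
 M(\mathcal E)=\int_Z|\{z':(z,z')\in\mathcal E\}|\dd\nu(z).
\]
The cost of $\calR$ is the infimum of $M(\mathcal E)$ over the sets $\mathcal E$ which generate $\calR$. It is at least one when all classes are infinite. If a Borel set $Z_0$ meets every class, then
\begin{equation}\label{eq:induction}
 \cost(\calR)-1=\cost(\calR|_{Z_0})-\nu(Z_0),
\end{equation}
where the right-hand side is computed with the restriction of $\nu$ \cite[Proposition II.6]{GaboriauCost}. For an essentially free p.m.p.\ action of an infinite group $\Gamma$, the cost is at least $1+b_1^{(2)}(\Gamma)$ \cite{GaboriauBetti}.

Suppose that $G$ is unimodular and acts on the right, essentially freely and preserving the measure, on a standard probability space $Y$. A \emph{cross section} is a Borel set $Z\subset Y$ such that $ZG$ is conull and the map $Z\times W\to Y$ is injective for some identity neighbourhood $W$. We need three facts from \cite[\S4.1]{KPV}.
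\begin{enumerate}[label=(\alph*),leftmargin=2.4em]
\item There is a cross section $Z$ such that $ZW'$ is invariant and conull for some compact set $W'$.
\item For every cross section $Z$, the restriction $\calR_Z$ of the orbit relation to $Z$ is a countable Borel equivalence relation, and it preserves a canonical probability measure.
\item The relations of two cross sections have isomorphic restrictions to suitable sets meeting almost every class, by an isomorphism which scales the measure by a constant.
\end{enumerate}
By \eqref{eq:induction} and (c), if one cross section relation has cost one, then they all do.

Finally, we recall Gabber's estimate \cite[Lemma 1]{Soule}. If the columns of an integer matrix of rank $k$ have Euclidean norm at most $L\ge1$, then the torsion subgroup of its cokernel has order at most $L^k$.

\section{Narrow times and volume growth}\label{sec:growth}

In the first two subsections we assume that $G$ contains no rank one isometry.

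\subsection{Narrow times}

For a geodesic $\sigma:[0,T]\to X$ and an integer $j\in[0,T]$, consider the lens
\[
 L(\sigma,j)=B(\sigma(0),j+1)\cap B(\sigma(T),T-j+1).
\]
It is convex and contains $\sigma(j)$. We call $j$ a \emph{$w$-narrow time} of $\sigma$ if $L(\sigma,j)\subset B(\sigma(j),w)$. The next proposition is in the spirit of the criteria for rank one isometries in \cite{KentRicks,PSZ}.

\begin{proposition}\label{prop:narrow}
For every $w>0$ there is $N$ such that no geodesic segment in $X$ has more than $N$ times which are $w$-narrow.
\end{proposition}

\begin{proof}
Suppose that this fails for some $w$, and let $m\ge1$ be an integer. The geodesics $[-m,m]\to X$ which send $0$ into $B(o,c)$ form a compact set in the uniform metric. Cover it by finitely many sets of diameter at most $1/m$, say $q$ of them.

By assumption, some segment $\sigma$ has $q+1$ narrow times which are at distance at least $m$ from each other and from both endpoints. For each such time $j$, choose $g_j\in G$ with $g_j\sigma(j)\in B(o,c)$. There are two such times $j<j'$ for which the geodesics
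\[
 \alpha_m(u)=g_j\sigma(j+u),\qquad \beta_m(u)=g_{j'}\sigma(j'+u)
\]
are within $1/m$ of each other on $[-m,m]$. Put $\gamma_m=g_jg_{j'}^{-1}$ and $T_m=j'-j\ge m$. Then
\begin{equation}\label{eq:return}
 \gamma_m\beta_m(0)=\alpha_m(T_m),\qquad \gamma_m^{-1}\alpha_m(0)=\beta_m(-T_m).
\end{equation}
Along a subsequence, $\alpha_m$ and $\beta_m$ converge locally uniformly to the same geodesic line $\ell$. Therefore $\alpha_m(T_m)\to\ell(+\infty)$ and $\beta_m(-T_m)\to\ell(-\infty)$. The points $\alpha_m(0)$ and $\beta_m(0)$ stay bounded, so \eqref{eq:return} gives $\gamma_m^{\pm1}o\to\ell(\pm\infty)$.

Suppose that $\ell$ bounds a flat half-plane. Let $p$ be the point of this half-plane at height $w+1$ above $\ell(0)$. For a sufficiently large fixed $u$,
\[
 d(\ell(\pm u),p)=\sqrt{u^2+(w+1)^2}<u+1.
\]
Hence, for large $m$, we have $d(\alpha_m(\pm u),p)\le u+1$ and $d(\alpha_m(0),p)>w$. By the triangle inequality, $g_j^{-1}p$ lies in $L(\sigma,j)$. Its distance from $\sigma(j)$ exceeds $w$, although $j$ is a narrow time.

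So $\ell$ bounds no flat half-plane. By Lemma~\ref{lem:closing}, $\gamma_m$ has rank one for large $m$, contrary to our assumption on $G$.
\end{proof}

\subsection{Counting factorizations}

We average over the far endpoint of a segment with Patterson's weights, as in the proof of the shadow lemma.

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Fix $w>0$, and let $N$ be given by Proposition~\ref{prop:narrow}. Put $b=c+2$ and $\kappa=v(1)/(2c+3)$. For $g\in G$ and an integer $j\ge0$, let
\[
 H(g,j)=\{k\in G:\ |k|\le j+b,\ \ |k^{-1}g|\le|g|-j+b\}.
\]

Let $\sigma$ be the geodesic from $o$ to $go$, and suppose that $j\le|g|$ is not a $w$-narrow time of $\sigma$. By convexity, $L(\sigma,j)$ contains a segment of length $w$. It therefore contains at least $w/(2c+3)$ points $p_i$ at mutual distances at least $2c+3$. The sets $\{k:d(ko,p_i)\le c+1\}$ are pairwise disjoint subsets of $H(g,j)$. Lemma~\ref{lem:volume}(i) now gives $\mu(H(g,j))\ge\kappa w$. Consequently, each $g\in G$ belongs to at most $N$ of the Borel sets
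\[
 F_j=\{g\in G:\ |g|\ge j,\ \ \mu(H(g,j))<\kappa w\}.
\]

For $s>h$, the integral $\Phi(s)=\int_Ge^{-s|g|}\dd\mu(g)$ is finite. Let $P_s$ be the probability measure $\Phi(s)^{-1}e^{-s|g|}\dd\mu(g)$. We have $\Phi(s)\to\infty$ as $s\downarrow h$. For $h=0$ this holds because $\mu(G)=\infty$. For $h>0$ it follows from Lemma~\ref{lem:volume}(iii) and the identity $\Phi(s)=s\int_0^\infty e^{-st}v(t)\dd t$. In particular, $P_s(B_j)\to0$ for each fixed $j$.

If $k\in H(g,j)$, then $e^{-s|g|}\le e^{-s(j-b)}e^{-s|k^{-1}g|}$. Fubini's theorem and left invariance give
\[
 \int_G\mu(H(g,j))\dd P_s(g)
 \le\frac{e^{-s(j-b)}}{\Phi(s)}\int_{B_{j+b}}\int_Ge^{-s|k^{-1}g|}\dd\mu(g)\dd\mu(k)
 =e^{-s(j-b)}v(j+b).
\]
The integral on the left is at least $\kappa w\,(1-P_s(B_j)-P_s(F_j))$.

Choose a sequence $s_i\downarrow h$ along which $P_{s_i}(F_j)$ converges for every $j$, and call the limit $\varepsilon_j$. Then
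\[
 e^{-h(j-b)}v(j+b)\ge\kappa w\,(1-\varepsilon_j)\qquad(j\ge0).
\]
Since $\sum_jP_s(F_j)\le N$ for all $s$, we have $\sum_j\varepsilon_j\le N$, and so $\varepsilon_j\to0$. Thus
\[
 \liminf_{j\to\infty}e^{-hj}v(j+b)\ge\kappa e^{-hb}w.
\]
The constants $\kappa$ and $b$ do not depend on $w$. Since $w$ is arbitrary and $v$ is nondecreasing, the theorem follows.
\end{proof}

\begin{corollary}\label{cor:doubling}
If $G$ contains no rank one isometry, then for every $D\ge0$,
\[
 \liminf_{t\to\infty}\frac{v(2t+D)}{v(t)^2}=0.
\]
\end{corollary}

\begin{proof}
Otherwise, Lemma~\ref{lem:volume}(ii) provides $\varepsilon>0$ with $v(2t)\ge\varepsilon v(t)^2$ for all large $t$. Iteration gives $\varepsilon v(2^kt)\ge(\varepsilon v(t))^{2^k}$ for all $k$. Take logarithms, divide by $2^kt$, and let $k\to\infty$. The result is $\varepsilon v(t)\le e^{ht}$ for all large $t$, which contradicts Theorem~\ref{thm:growth}.
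\end{proof}

\subsection{Spaces with many flats}

\begin{lemma}\label{lem:flats}
Suppose that any two points of $X$ lie in an $r$-flat, where $r\ge2$, and let $D\ge0$. There is $C$ such that, for all large $t$,
\[
 v(t)\ge C^{-1}t^r,\qquad v(2t+D)\le Ct^{(1-r)/2}v(t)^2.
\]
\end{lemma}

\begin{proof}
For large $t$, a Euclidean $k$-disc of radius $t$ contains at least a constant times $t^k$ points at mutual distances at least $2c+3$. Applying this to a flat through $o$ and using Lemma~\ref{lem:volume}(i) gives the first inequality.

Let $|g|\le2t$, and choose an $r$-flat through $o$ and $go$. In this flat, take an $(r-1)$-disc of radius $\sqrt t$ which is centred at the midpoint of $[o,go]$ and orthogonal to this segment. Each point of the disc is within $t+1$ of both $o$ and $go$. By Lemma~\ref{lem:volume}(i), the elements $k$ with $|k|,|k^{-1}g|\le t+c+2$ form a set of measure at least a constant times $t^{(r-1)/2}$. Integrate over $g\in B_{2t}$ and apply Lemma~\ref{lem:volume}(ii).
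\end{proof}

\section{Sparse covers of cocompact quotients}\label{sec:covers}

Let $\Gamma<G$ be a cocompact lattice whose conjugates all meet the identity neighbourhood $U$ trivially. Fix a compact symmetric identity neighbourhood $W\subset B_1$ with $W^2\subset U$.

Each set $zW$ injects into $\Gamma\backslash G$. Choose a maximal family of pairwise disjoint sets $\Gamma zW$ in $\Gamma\backslash G$, and let $Z$ be the union of the corresponding cosets $\Gamma z$. Then $Z$ is a $\Gamma$-invariant $(W,W^2)$-scaffold, and
\begin{equation}\label{eq:scaffold-size}
 |\Gamma\backslash Z|\le\vol(\Gamma\backslash G)/\mu(W).
\end{equation}
Let $A$ and $D$ be the constants of Lemma~\ref{lem:scaffold}, and put $\Delta=Av(D)$. These constants depend on $W$ but not on $\Gamma$.

\subsection{From a cover to a presentation}

We record a cover of $Z$ by a map $f$ which sends each point to the centre of a set containing it. The following lemma takes the place of the nerve lemma, so the cover does not have to be good.

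\begin{lemma}\label{lem:nerve}
Let $f:Z\to Z$ be $\Gamma$-equivariant, and let $E(f)$ be the number of $\Gamma$-orbits of pairs $(f(x),f(x'))$ with $d(x,x')\le D$. Then
\[
 d(\Gamma)\le E(f),\qquad\log|H_1(\Gamma;\bbZ)_{\tors}|\le E(f)\log3.
\]
\end{lemma}

\begin{proof}
Let $Q\subset\mathsf E(Z)$ be the image of $P_D(Z)$ under $f$. The group $\Gamma$ acts freely on all three complexes. The quotient $\Gamma\backslash Q$ is a finite connected $2$-complex with $E(f)$ edges.

Both $P_D(Z)$ and $\mathsf E(Z)$ are simply connected, so the composite
\[
 \Gamma\backslash P_D(Z)\longrightarrow\Gamma\backslash Q\longrightarrow\Gamma\backslash\mathsf E(Z)
\]
induces an isomorphism of fundamental groups. Hence $\Gamma$ is a retract of $\pi_1(\Gamma\backslash Q)$, which gives the first inequality.

It also follows that $H_1(\Gamma;\bbZ)$ is a direct summand of $H_1(\Gamma\backslash Q;\bbZ)$. The torsion of the latter group is that of the cokernel of the boundary map on $2$-chains. This map has rank at most $E(f)$, and its columns have norm at most $3$. Gabber's estimate gives the second inequality.
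\end{proof}

\subsection{The random cover}

Let $t\ge D$. Call $x\in Z$ \emph{thin} if $d(x,\gamma x)\le4t+D$ for some nontrivial $\gamma\in\Gamma$, and \emph{thick} otherwise. Let $\theta$ be the number of orbits of thin points.

\begin{proposition}\label{prop:edges}
For $0<K\le v(t)/A$, there is an equivariant map $f:Z\to Z$ such that
\[
 E(f)\le|\Gamma\backslash Z|\left(2\Delta e^{-K}+\frac{KA}{v(t)}+K^2A^3\,\frac{v(2t+D)}{v(t)^2}\right)+2\Delta\theta.
\]
\end{proposition}

\begin{proof}
Select each $\Gamma$-orbit in $Z$ independently with probability $\lambda=KA/v(t)$. A thick point $x$ is \emph{covered} if $Z(x,t)$ contains a selected point. In that case let $f(x)$ be one such point, chosen for orbit representatives and extended equivariantly. Call all other points \emph{exceptional}, and put $f(x)=x$ for them.

If $x$ is thick, the points of $Z(x,t)$ lie in distinct orbits. By \eqref{eq:balls}, the probability that $x$ is not covered is at most $(1-\lambda)^{v(t)/A}\le e^{-K}$. The expected number of exceptional orbits is therefore at most $|\Gamma\backslash Z|e^{-K}+\theta$. Each point belongs to at most $2\Delta$ ordered pairs of diameter at most $D$. So pairs $(x,x')$ with an exceptional member contribute at most
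\[
 2\Delta\bigl(|\Gamma\backslash Z|e^{-K}+\theta\bigr)
\]
to the expectation of $E(f)$.

Now let $x,x'$ be covered, with $d(x,x')\le D$. The points $y=f(x)$ and $y'=f(x')$ are selected, and $d(y,y')\le2t+D$. Because $x$ is thick, every nontrivial element of $\Gamma$ moves $y$ by more than $2t+D$. Thus either $y=y'$, or $y$ and $y'$ lie in different orbits. The expected number of orbits of pairs $(y,y')$ with these properties is at most
\[
 |\Gamma\backslash Z|\bigl(\lambda+\lambda^2Av(2t+D)\bigr).
\]
Add the two contributions, and take an outcome for which $E(f)$ does not exceed its expectation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homology}]
By uniform discreteness, the same $W,A,D,\Delta$ serve for all $\Gamma_n$. Fix $K$, and fix $t\ge D$ with $v(t)\ge KA$.

If $x$ is thin, then $\Gamma_nxW\subset(\Gamma_n\backslash G)_{\le4t+D+2}$. For distinct orbits these sets are disjoint and have measure $\mu(W)$. BS convergence therefore gives $\theta=o(\vol(\Gamma_n\backslash G))$. By \eqref{eq:scaffold-size}, Lemma~\ref{lem:nerve} and Proposition~\ref{prop:edges}, the upper limit of the ratio in the theorem is at most
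\[
 \frac{1+\log3}{\mu(W)}\left(2\Delta e^{-K}+\frac{KA}{v(t)}+K^2A^3\,\frac{v(2t+D)}{v(t)^2}\right).
\]
Let $t\to\infty$ along a sequence supplied by Corollary~\ref{cor:doubling}, and then let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
For $R\ge1$ we may take $U=B_1$ and $W=B_{1/2}$. Put $t=(2R-D-1)/4$, so that there are no thin points, and put $K=(r-1)\log t$. By Lemma~\ref{lem:flats}, when $R$ is large the hypotheses of Proposition~\ref{prop:edges} hold, and each of the three terms in its bracket is $O(t^{(1-r)/2}(\log t)^2)$. The bound now follows from \eqref{eq:scaffold-size} and Lemma~\ref{lem:nerve}.
\end{proof}

\section{Fixed price one}\label{sec:price}

A non-uniform lattice has no cocompact scaffold of the kind used above. We find one in the induced action of $G$ instead. Independent sampling is then imitated by a Borel colouring.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
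By Lemma~\ref{lem:lattice}, $G$ contains no rank one isometry. It is unimodular because it has a lattice.

Let $\Gamma$ act essentially freely on a standard probability space $\Omega$, preserving the measure. The right action of $G$ on $Y=\Gamma\backslash(\Omega\times G)$ is essentially free and preserves a finite measure. The image of $\Omega\times\{1\}$ is a cross section, and its relation is the orbit relation of $\Gamma$ on $\Omega$. So it is enough to show that one cross section relation has cost one.

Discard an invariant null set, so that the action is free, and choose a cross section $Z$ with $ZW'=Y$ for a compact identity neighbourhood $W'$. Let $\nu$ be its invariant probability measure. There is a compact identity neighbourhood $W$ such that, for each $z\in Z$, the set $\{g\in G:zg\in Z\}$ is a $(W,W')$-scaffold. We identify this set with the $\calR_Z$-class of $z$. The classes are then infinite, and they carry the Borel pseudometric $d(z,zg)=|g|$.

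Let $A,D$ be as in Lemma~\ref{lem:scaffold}, and put $\Delta=Av(D)$. Balls satisfy \eqref{eq:balls}, and the pairs at distance at most $D$ generate $\calR_Z$.

Fix $K>0$ and $t\ge D$ with $\lambda=KA/v(t)\le1$. The Borel graph joining distinct points at distance at most $2t+D$ is locally finite. It therefore has a proper Borel colouring $\chi:Z\to\mathbb N$ \cite{KST}. Select each colour independently with probability $\lambda$, and call a point selected if its colour is. Distinct points at distance at most $2t+D$ are then selected independently.

If the ball $Z(z,t)$ contains a selected point, let $f(z)$ be the one of least colour. Otherwise call $z$ exceptional and put $f(z)=z$. The map $f$ is Borel, and each point is exceptional with probability at most $e^{-K}$. Consider the sets
\begin{align*}
 \mathcal E_0&=\{(z,f(z)):z\in Z\},\\
 \mathcal E_1&=\{(f(z),f(z')):d(z,z')\le D,\ z\text{ or }z'\text{ is exceptional}\},\\
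 \mathcal E_2&=\{(y,y'):y\ne y'\text{ are selected and }d(y,y')\le2t+D\}.
\end{align*}
If $d(z,z')\le D$, then each step of the path $z,f(z),f(z'),z'$ is either trivial or, up to orientation, in one of these sets. Their union therefore generates $\calR_Z$.

We have $M(\mathcal E_0)=1$. The map $(z,z')\mapsto(f(z),f(z'))$ does not increase mass. Indeed, $Z$ is a countable union of Borel sets on which $f$ is injective, and on each of them $f$ preserves $\nu$. Hence $M(\mathcal E_1)$ is at most $2\Delta$ times the measure of the exceptional set, and its expectation is at most $2\Delta e^{-K}$. By independence and \eqref{eq:balls}, the expectation of $M(\mathcal E_2)$ is at most $\lambda^2Av(2t+D)$. For some selection of colours we thus obtain
\[
 1\le\cost(\calR_Z)\le1+2\Delta e^{-K}+K^2A^3\,\frac{v(2t+D)}{v(t)^2}.
\]
By Corollary~\ref{cor:doubling}, the last term can be made arbitrarily small with $K$ fixed. Letting $K\to\infty$ gives $\cost(\calR_Z)=1$.
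\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:osin}]
If $b_1^{(2)}(\Gamma)>0$, then every essentially free p.m.p.\ action has cost greater than one. Under either hypothesis, then, $\Gamma$ does not have fixed price one. By Theorem~\ref{thm:main}, it contains a rank one isometry.

The group $\Gamma$ is infinite. It is not virtually cyclic, since infinite amenable groups have fixed price one. A group which acts properly on a proper CAT(0) space and contains a rank one isometry is either virtually cyclic or acylindrically hyperbolic \cite{Sisto,OsinAH}. This proves the corollary.
\end{proof}

\end{document}
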